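\documentclass[leqno,a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\cO{\mathcal{O}}
\def\cD{\mathcal{D}}
\def\s{\sigma}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Nm}{N}

\begin{document}

\title[Nonlinear $q$-difference equations]{Differential transcendence of the solutions of nonlinear $q$-difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

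\begin{abstract}
We study the formal solutions of rational $q$-difference systems $F(qx)=\Phi(x,F(x))$, of any order and not necessarily linear. We prove that a differentially algebraic solution is rational in two situations: when $q$ is transcendental, and when $q$ is not a root of unity and the degrees of the iterates of $\Phi$ grow polynomially. The second situation contains the linear equations, where the result is due to Adamczewski, Dreyfus and Hardouin, and the $q$-Painlev\'e equations. Some hypothesis is needed, since the exponential solves such a system whenever $q$ is an algebraic integer. The proofs are arithmetic and use no Galois theory. When $q$ depends on a parameter $t$, we obtain the same alternative for the derivative with respect to $t$. The argument that passes from $t$ to $x$ also applies to walks in the quarter plane with arbitrary steps.
\end{abstract}

\maketitle
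\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Many functions are known through a difference equation, and one would like to decide from this equation whether they also satisfy a differential equation. The case of $q$-difference equations is a basic one. These equations count lattice paths by area, they govern the walks in the quarter plane whose kernel curve has genus zero \cite{DHRS,DH}, and they describe the invariant curves of rational maps.

Let $k$ be a field of characteristic zero and let $q\in k^*$ be an element which is not a root of unity. We consider the solutions $F=(F_1,\dots,F_m)\in k((x))^m$ of a system
\begin{equation}\label{eq:system}
F(qx)=\Phi(x,F(x)),\qquad \Phi\in k(x,Y_1,\dots,Y_m)^m. \tag{S}
\end{equation}
This covers every scalar equation of the form
$$f(q^mx)=R\bigl(x,f(x),\dots,f(q^{m-1}x)\bigr)$$
with $R$ rational. A series $f\in k((x))$ is called
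\begin{itemize}
\item \emph{rational} if it belongs to $k(x)$;
\item \emph{differentially algebraic} if $f,f',f'',\dots$ are algebraically dependent over $k(x)$;
\item \emph{differentially transcendental} otherwise.
\end{itemize}

For linear equations the picture is complete. After the work of Ramis \cite{Ram}, Ishizaki \cite{Ish}, and Hardouin and Singer \cite{HS}, Adamczewski, Dreyfus and Hardouin \cite{ADH} proved that a formal solution is either rational or differentially transcendental. Derivatives with respect to a parameter which moves $q$ were studied by Di Vizio and Hardouin \cite{DVH}. Dreyfus and Hardouin \cite{DH} used them, for linear equations of order one, to determine the nature of the generating functions of quadrant walks with respect to the length variable.

Much less is known for nonlinear equations. Ritt \cite{Rit} treated the autonomous equation $f(qx)=R(f(x))$, where the exceptions come from exponential and elliptic functions; see also \cite{BB}. Nishioka \cite{Nis} gave a criterion for Riccati equations. To our knowledge, no general alternative was available in higher order.

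\subsection*{Statement of the main result}

We say that \eqref{eq:system} has \emph{polynomial degree growth} if the degree in $Y$ of the map which sends $F(x)$ to $F(q^nx)$ is bounded by a polynomial in $n$ (Definition~\ref{def:growth}). This is a standard test of integrability for discrete systems \cite{BV}.

\begin{thmintro}[Theorems \ref{thm:trans} and \ref{thm:alg} below]\label{thm:main}
Let $F\in k((x))^m$ be a solution of \eqref{eq:system}.
\begin{enumerate}
\item If $q$ is transcendental over $\Q$, then every element of the field $k(x)(F_1,\dots,F_m)$ is either rational or differentially transcendental.
\item If \eqref{eq:system} has polynomial degree growth and $F_1,\dots,F_m$ are differentially algebraic, then they are rational.
\end{enumerate}
\end{thmintro}

Thus a nonrational differentially algebraic solution can exist only if $q$ is algebraic \emph{and} the degrees grow faster than any polynomial. Such solutions do exist. If $q$ is an algebraic integer, say $q^m=\sum_{i<m}a_iq^i$ with $a_i\in\Z$, then $f(x)=e^x$ satisfies
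$$f(q^mx)=\prod_{i<m}f(q^ix)^{a_i}.$$

Part (1) puts no restriction on $\Phi$. For autonomous systems, it gives an analogue of Ritt's theorem in any dimension for transcendental multipliers. Part (2) contains the $q$-difference case of \cite{ADH}, with a new proof. It also applies to all the $q$-Painlev\'e equations of Sakai's list, for all values of the parameters and all $q$ which are not roots of unity (Example~\ref{ex:growth}).

We now let $q$ depend on a parameter. Suppose that $k$ carries a derivation $\partial_t$, extended to $k((x))$ coefficientwise. For a derivation $D$, an element $f$ is \emph{$D$-algebraic} over a field if $f,Df,D^2f,\dots$ are algebraically dependent over that field.

\begin{thmintro}[\S\ref{sec:param} below]\label{thm:param}
Assume that $\partial_t q\neq0$ and let $D=\partial_t+a\,x\frac{d}{dx}$ with $a\in k(x)$. Let $F$ be a solution of \eqref{eq:system}. Then every element of $k(x)(F_1,\dots,F_m)$ which is $D$-algebraic over $k(x)$ is rational.
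\end{thmintro}

This extends to nonlinear equations of any order the transcendence with respect to $t$ obtained in \cite{DH} in genus zero. The term $a\,x\frac d{dx}$ accounts for the change of variable used there.

The step from $t$ to $x$ in the proof of Theorem~\ref{thm:param} is very general, and it applies directly to walks. Fix a finite set of steps in $\Z^2$ with nonzero complex weights, and a starting point in $\Z_{\geq0}^2$. Let $Q(x,y,t)$ count the walks that stay in the quarter plane, where $x,y$ mark the endpoint and $t$ marks the length.

\begin{thmintro}[\S\ref{sec:walks} below]\label{thm:walks}
If $Q(x,y,t)$ is $\frac d{dt}$-algebraic over $\C(x,y,t)$, then it is also $\frac d{dx}$-algebraic and $\frac d{dy}$-algebraic over $\C(x,y,t)$.
\end{thmintro}

For small steps, this implication is the main result of \cite{DH}, where it is proved by uniformizing the kernel curve. See \cite{DEPR,Har} for its counterpart for linear differential equations. Here the steps, and therefore the genus of the kernel curve, are arbitrary.

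\subsection*{Strategy of the proof}

The proofs in \cite{HS,ADH,DH} rely on the Galois groups of linear difference equations. We use instead the arithmetic of the Taylor coefficients, in the tradition of P\'olya, Popken and Mahler \cite{Mah}, and the rationality criterion of Borel and Dwork \cite{Dwo}. Arithmetic criteria of this kind were applied to pairs of linear $q$-difference equations by B\'ezivin and Boutabaa \cite{BezB}.

As in \cite{DH}, we work with an absolute value, possibly nonarchimedean, such that $|q|>1$. The system then continues any convergent solution to a meromorphic function on the whole line, and this makes its Hankel determinants very small. The differential equation gives an arithmetic lower bound for those which are not zero.

When $q$ is transcendental, the $n$-th coefficient is computed by two recurrences. The first divides by a polynomial in $n$ and the second by a polynomial in $q^n$. We show that these two denominators have no common zero outside a fixed finite set. So almost no denominator actually occurs, and the product formula concludes.

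When $q$ is algebraic, the two denominators may have common factors, as they do for $e^x$. We then need a bound on the growth of the meromorphic continuation. We deduce it from the growth of the degrees, by comparing the iterates of orders $n$ and $2n$.

\subsection*{Organization of the paper}
Section~\ref{sec:systems} introduces the systems, the recurrences and the rationality criterion. Section~\ref{sec:trans} treats transcendental $q$ and Section~\ref{sec:alg} treats algebraic $q$. Section~\ref{sec:deriv} contains the proofs of Theorems~\ref{thm:param} and~\ref{thm:walks}. In order to keep the main arguments short, the arithmetic estimates are proved in Appendix~\ref{app:arith} and the analytic ones in Appendix~\ref{app:analytic}.

\section{Rational $q$-difference systems}\label{sec:systems}

We write $\s f(x)=f(qx)$ and $\delta=x\frac d{dx}$. A series is differentially algebraic if and only if it is $\delta$-algebraic over $k(x)$. Such series form a field which is stable under $\s$. The letter $C$ denotes positive constants that may change from line to line.

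\subsection{The systems and their degrees}\label{sec:degrees}

When we say that $F$ solves \eqref{eq:system}, it is understood that the components of $\Phi$ are regular at $Y=F(x)$. The iterates of the system are defined by
$$\Phi^{[1]}=\Phi,\qquad \Phi^{[n+1]}(x,Y)=\Phi\bigl(q^nx,\Phi^{[n]}(x,Y)\bigr).$$
They are regular at $Y=F(x)$, and $F(q^nx)=\Phi^{[n]}(x,F(x))$.

In homogeneous coordinates, $\Phi^{[n]}$ is given by a vector $P^{[n]}$ of $m+1$ polynomials in $k[x,X_0,\dots,X_m]$. These polynomials have no common factor and are homogeneous of the same degree $d_n$ in $X$. With $\gamma=(1,F_1,\dots,F_m)$, we have
\begin{equation}\label{eq:homog}
P^{[n]}(x,\gamma(x))=u_n(x)\,\gamma(q^nx),\qquad u_n\in k((x))^* .
\end{equation}

\begin{defi}\label{def:growth}
The system has \emph{polynomial degree growth} if $d_n=O(n^c)$ for some $c$.
\end{defi}

\begin{ex}\label{ex:growth}
Linear systems and Riccati equations satisfy $d_n\leq1$. The $q$-Painlev\'e equations of Sakai's list \cite{Sak} are systems \eqref{eq:system} with $m=2$. Takenawa \cite{Tak} proved that they satisfy $d_n=O(n^2)$, and specializing the parameters cannot increase $d_n$. By Theorem~\ref{thm:main}, a nonrational formal solution of one of these equations has a differentially transcendental component.
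\end{ex}

\begin{rmk}\label{rmk:normal}
The series $x^eF(x)$ and $F(q^ex)$, for $e\in\Z$, solve systems with the same degrees $d_n$. So we may assume that $F\in k[[x]]^m$. Puiseux series and expansions at infinity reduce to our setting by a change of variable. Replacing $q$ by $1/q$ handles the equations which express $F(x)$ in terms of $F(qx)$.
\end{rmk}

\subsection{Recurrences for the coefficients}

The next lemma goes back to Hurwitz \cite{Hur} for differential equations. The same proof works for $\s$.

\begin{lemma}\label{lem:rec}
Let $\theta=\delta$ or $\theta=\s$, and set accordingly $\theta_n=n$ or $\theta_n=q^n$. Let $f=\sum f_nx^n\in k[[x]]$ be such that $f,\theta f,\dots,\theta^sf$ are algebraically dependent over $k(x)$. There is a nonzero $I\in k[X]$ with the following property. For every large $N$, there exists $R\in k[x,Y_0,\dots,Y_s]$ such that the series $g=\sum_{n\geq1}g_nx^n$, where $g_n=f_{N+n}$, satisfies
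\begin{equation}\label{eq:rec}
I(\theta_{N+n})\,g_n=[x^{n-1}]\,R(x,g,\theta g,\dots,\theta^sg)\quad\text{and}\quad I(\theta_{N+n})\neq0
\end{equation}
for all $n\geq1$.
\end{lemma}

\begin{proof}
Choose a nonzero $P\in k[x][Y_0,\dots,Y_s]$, of minimal degree in $Y$, which vanishes at $(f,\dots,\theta^sf)$. The values $P_j\in k[[x]]$ of the derivatives $\partial P/\partial Y_j$ at this point are not all zero. Let $a$ be their minimal order and set $I=\sum_j([x^a]P_j)X^j$. Since the $\theta_n$ are distinct, $I(\theta_n)\neq0$ for large $n$.

Let $N>a$ and write $f=p+x^Ng$ with $\deg p\leq N$. We have $\theta^j(x^Ng)=x^Ng^{\langle j\rangle}$, where $g^{\langle j\rangle}=\sum_n\theta_{N+n}^jg_nx^n$ is a linear combination of $g,\dots,\theta^jg$. Taylor's formula at $(p,\dots,\theta^sp)$ gives
$$0=A+x^N\sum_jA_j\,g^{\langle j\rangle}+x^{2N}B .$$
Here $A$ and the $A_j$ belong to $k[x]$, we have $A_j\equiv P_j \bmod x^{N+1}$, and $B$ is a polynomial in $x$ and the $g^{\langle j\rangle}$. As $g(0)=0$, the polynomial $A$ is divisible by $x^{N+a+1}$. Dividing by $x^{N+a}$, we find $\sum_j([x^a]P_j)g^{\langle j\rangle}=xR(x,g,\dots,\theta^sg)$ for some polynomial $R$. This is \eqref{eq:rec}.
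\end{proof}

The right-hand side of \eqref{eq:rec} is a sum of $O(n^{\deg R})$ terms of the form
\begin{equation}\label{eq:terms}
c\,\prod_{i=1}^{l}\theta_{n_i}^{e_i}g_{n_i},\qquad l\leq\deg R,\quad e_i\leq s,\quad n_i\geq1,\quad \sum_i n_i\leq n-1,
\end{equation}
where $c$ is a coefficient of $R$. In particular, the coefficients of $f$ lie in a finitely generated field.

\subsection{A rationality criterion}

For $f\in k[[x]]$, consider the determinants
$$\Delta_n(f)=\det(f_{n+i-j})_{0\leq i,j<n}.$$
Up to sign, they are the Hankel determinants of $(f-f_0)/x$. By Kronecker's criterion \cite[Chapter~I]{Sal}, $f$ is rational if and only if $\Delta_n(f)=0$ for all large $n$.

Given an absolute value on $k$, archimedean or not, and $r>0$, we set $|f|_r=\sum_n|f_n|r^n$. This is a submultiplicative norm on the ring of series for which it is finite. We say that $f$ \emph{converges} if $|f|_r<\infty$ for some $r>0$. The following estimate is the one behind the Borel--Dwork criterion \cite{Dwo}.

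\begin{lemma}\label{lem:hankel}
Let $h\in k[[x]]$ be such that $h(0)=1$, $|h|_r\leq M$ and $|hf|_r\leq M$. Then
$$|\Delta_n(f)|\leq(2n)!\,M^{2n}\,r^{-n^2}.$$
\end{lemma}

\begin{proof}
The number $\Delta_n(f)$ is the determinant of the $2n$ vectors $x^j$ and $x^jf$, for $0\leq j<n$, in the monomial basis of $k[x]/(x^{2n})$. Multiplication by $h$ has determinant one, so we may use the vectors $x^jh$ and $x^jhf$ instead. Their $i$-th coordinates are bounded by $Mr^{j-i}$. Each term of the determinant is therefore at most $M^{2n}r^{n(n-1)-n(2n-1)}$.
\end{proof}

\section{Formal solutions, transcendental case}\label{sec:trans}

In this section, we prove the first part of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:trans}
Assume that $q$ is transcendental over $\Q$ and let $F$ be a solution of \eqref{eq:system}. If $f\in k(x)(F_1,\dots,F_m)$ is differentially algebraic, then $f$ is rational.
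\end{thm}

The proof has three steps.
\begin{itemize}
\item[Step 1:] we view $k$ as a function field of one variable and bound the coefficients of $f$ at all its places (\S\ref{sec:integrality}).
\item[Step 2:] we continue $f$ to the whole line at a pole of $q$ (\S\ref{sec:cont}).
\item[Step 3:] we apply the product formula to $\Delta_n(f)$ (\S\ref{sec:concl}).
\end{itemize}

\subsection{Integrality of the coefficients}\label{sec:integrality}

After multiplying $f$ by a power of $x$, we assume that $f\in k[[x]]$. The field $k(x)(F_1,\dots,F_m)$ is stable under $\s$ and finitely generated over $k(x)$. Its subfield $k(x)(f,\s f,\s^2f,\dots)$ is then finitely generated too. Hence, for some $s$,
\begin{equation}\label{eq:explicit}
\s^sf\in L:=k(x)(f,\s f,\dots,\s^{s-1}f).
\end{equation}

By Lemma~\ref{lem:rec}, we may replace $k$ by a finitely generated field. We choose it to contain $q$, the coefficients of $f$, those of a differential equation for $f$, and those of the relation \eqref{eq:explicit}.

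Complete $q$ to a transcendence basis $q,T_1,\dots,T_\ell$ of $k$ over $\Q$, and set $k_0=\Q(T_1,\dots,T_\ell)$. Then $k$ is a function field of one variable over $k_0$. In this section, a \emph{place} means a place $w$ of $k$ which is trivial on $k_0$. We normalize the absolute values so that $\prod_w|\alpha|_w=1$ for $\alpha\in k^*$. Note that the residue fields have characteristic zero.

\begin{prop}\label{prop:eisenstein}
The series $f$ converges at every place. Moreover, there is a finite set $\Sigma$ of places such that $|f_n|_w\leq1$ for all $n$ and all $w\notin\Sigma$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:rec} with $\theta=\delta$ and with $\theta=\s$. We get nonzero polynomials $I,J\in k[X]$ and, for every large $N$, two recurrences
\begin{align}
I(N+n)\,g_n&=[x^{n-1}]\,R(x,g,\delta g,\dots),\label{eq:recI}\\
J(q^{N+n})\,g_n&=[x^{n-1}]\,\widetilde R(x,g,\s g,\dots).\label{eq:recJ}
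\end{align}

Fix a place $w$. Divide $I$ by one of its coefficients of largest absolute value. The reduction of the result is a nonzero polynomial over a field of characteristic zero, so it has finitely many integer roots. Therefore $|I(N+n)|_w$ is bounded below by a positive constant. By \eqref{eq:recI} and \eqref{eq:terms}, there is $C\geq1$ such that
$$|g_n|_w\leq C\max\Bigl\{\prod_i|g_{n_i}|_w\ :\ \sum_in_i\leq n-1\Bigr\}.$$
By induction, $|g_n|_w\leq C^n$. So $f$ converges at $w$.

By Lemma~\ref{lem:gcd}, we can choose $N$ and a finite set $\Sigma$ such that no place outside $\Sigma$ is a common zero of $I(n)$ and $J(q^n)$ for any $n>N$. Enlarge $\Sigma$ so that $q,f_0,\dots,f_N$ and the coefficients of $I,J,R,\widetilde R$ are integral outside $\Sigma$.

Let $w\notin\Sigma$, and suppose that $g_1,\dots,g_{n-1}$ are integral at $w$. The right-hand sides of \eqref{eq:recI} and \eqref{eq:recJ} are then integral. At least one of $I(N+n)$ and $J(q^{N+n})$ is a unit at $w$. Hence $g_n$ is integral at $w$, and we conclude by induction.
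\end{proof}

\subsection{Meromorphic continuation}\label{sec:cont}

Since $q$ is transcendental over $k_0$, there is a place $v$ with $|q|_v>1$.

\begin{lemma}\label{lem:cont}
For every $r>0$, there exists $h\in k[[x]]$ with $h(0)=1$ such that $|h|_r$ and $|hf|_r$ are finite at the place $v$.
\end{lemma}

\begin{proof}
Let $\mathcal A_r\subset k[[x]]$ be the ring of series whose norm $|\cdot|_r$ at $v$ is finite. By Proposition~\ref{prop:eisenstein}, the series $f,\dots,\s^{s-1}f$ belong to $\mathcal A_\rho$ for some $\rho>0$. So $L$ is contained in the fraction field of $\mathcal A_\rho$.

By \eqref{eq:explicit}, the field $L$ is stable under $\s$, and it contains $\s^nf$ for all $n\geq0$. Hence $f$ belongs to the fraction field of $\mathcal A_r$ for $r=\rho|q|_v^n$, and thus for every $r$. Take a denominator of $f$ and divide it by its term of lowest order. This gives $h$.
\end{proof}

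\subsection{Differential transcendence in the transcendental case}\label{sec:concl}

\begin{proof}[Proof of Theorem~\ref{thm:trans}]
We may assume that $v\in\Sigma$. For each $w\in\Sigma\setminus\{v\}$, choose $r_w>0$ such that $|f|_{r_w}$ is finite at $w$. Then choose $r_v$ so large that $\kappa:=\prod_{w\in\Sigma}r_w>1$.

Apply Lemma~\ref{lem:hankel} at each place of $\Sigma$. We take $h=1$ if $w\neq v$, and we take $h$ from Lemma~\ref{lem:cont} if $w=v$. Outside $\Sigma$ we have $|\Delta_n(f)|_w\leq1$. Therefore
$$\prod_w|\Delta_n(f)|_w\leq\kappa^{-n^2}e^{O(n\log n)}.$$
For large $n$, the right-hand side is less than $1$, and the product formula forces $\Delta_n(f)=0$. By Kronecker's criterion, $f$ is rational.
\end{proof}

\section{Formal solutions, algebraic case}\label{sec:alg}

In view of Theorem~\ref{thm:trans}, the second part of Theorem~\ref{thm:main} reduces to the following statement.

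\begin{thm}\label{thm:alg}
Assume that $q$ is algebraic over $\Q$ and that \eqref{eq:system} has polynomial degree growth. If all the components of a solution $F$ are differentially algebraic, then they are rational.
\end{thm}

The steps are parallel to those of Section~\ref{sec:trans}, but each one has to be quantitative. We assume that $F\in k[[x]]^m$ and, by Lemma~\ref{lem:rec}, that $k$ is finitely generated over $\Q$. We argue by contradiction, and suppose that a component $f$ of $F$ is not rational. The set
$$\mathcal N=\{n\geq2\ :\ \Delta_n(f)\neq0\}$$
is then infinite.

\subsection{Choice of an absolute value}

\begin{prop}\label{prop:lower}
There is an absolute value on $k$ such that
\begin{enumerate}
\item $|q|>1$;
\item the $n$-th coefficient of each component of $F$ has absolute value at most $e^{O(n\log^2n)}$;
\item $\log|\Delta_n(f)|\geq-Cn^2\log^2n$ for infinitely many $n\in\mathcal N$.
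\end{enumerate}
\end{prop}

\begin{proof}
We use the ring $\cO\subset k$ and the norm $\|\cdot\|$ defined in \S\ref{sec:size}. Lemma~\ref{lem:size} provides common denominators $D_n\in\cO\setminus\{0\}$ for $f_0,\dots,f_n$. For $n\in\mathcal N$, set
$$\alpha_n=D_{2n}^{\,n}\,\Delta_n(f).$$
This is an $n\times n$ determinant whose entries are of the form $D_{2n}f_i$ with $i\leq2n$. So $\alpha_n\in\cO\setminus\{0\}$ and $\log\|\alpha_n\|=O(n^2\log^2n)$.

Take the absolute value that Lemma~\ref{lem:liouville} attaches to this sequence. It satisfies (1). It also satisfies (3), because $|\alpha_n|\leq\|D_{2n}\|^n\,|\Delta_n(f)|$.

The denominator $D_n$ is of the form $a\prod_{j\leq n}I(j)^{\lfloor n/j\rfloor}$, and $|I(j)|\geq(j+1)^{-C}$. Hence $\log|D_n|\geq-Cn\log^2n$. Since $|f_n|\leq\|D_nf_n\|/|D_n|$, we obtain (2) for $f$. The same argument applies to each of the other components, with its own denominators.
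\end{proof}

\subsection{Meromorphic continuation}

We fix this absolute value. A differentially algebraic series may diverge, but the $q$-difference system rules this out.

\begin{prop}\label{prop:upper}
The components of $F$ converge, and there is $\rho>0$ with the following property. For every power of two $l\geq2$, there exists $h\in k[[x]]$ with $h(0)=1$ such that
$$\log|h|_r\leq e^{C\log^2l}\quad\text{and}\quad\log|hf|_r\leq e^{C\log^2l},\qquad\text{where } r=\rho|q|^l .$$
\end{prop}

\begin{proof}
Convergence follows from Lemma~\ref{lem:conv} and from parts (1) and (2) of Proposition~\ref{prop:lower}. The bounds are then given by Lemma~\ref{lem:growth}.
\end{proof}

\subsection{Differential transcendence in the algebraic case}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
For large $n$, let $l$ be the power of two such that $\log^3n\leq l<2\log^3n$. Then $e^{C\log^2l}\leq n$ once $n$ is large enough. By Proposition~\ref{prop:upper}, we may apply Lemma~\ref{lem:hankel} with $M=e^n$ and $r=\rho|q|^l$. This gives
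$$\log|\Delta_n(f)|\leq-n^2(\log n)^3\log|q|+O(n^2)$$
for all large $n\in\mathcal N$. This contradicts Proposition~\ref{prop:lower}(3).
\end{proof}

\begin{rmk}
Two cases are not settled by our method. The first is that of an algebraic $q$ together with superpolynomial degree growth. We do not know whether a nonrational differentially algebraic solution can then exist when $q$ is not an algebraic integer. The second is that of implicit equations $P(x,f,\dots,\s^sf)=0$ which are of degree at least two in both $f$ and $\s^sf$. For these, the continuation of Lemma~\ref{lem:cont} may be multivalued.
\end{rmk}

\section{The derivative with respect to a parameter}\label{sec:deriv}

\subsection{Transverse derivations}

Let $K\subset L$ be fields of characteristic zero, and let $\partial_1,\partial_2$ be commuting derivations of $L$ which preserve $K$. A \emph{direction} is a derivation $a\partial_1+b\partial_2$ with $(a,b)\in K^2\setminus\{0\}$. Two directions are \emph{transverse} if the corresponding pairs $(a,b)$ are not proportional.

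\begin{lemma}\label{lem:transverse}
Let $g_0,\dots,g_s\in L$ and let $D_0,\dots,D_s$ be directions such that $g_i$ is $D_i$-algebraic over $K$ for each $i$. Assume that $D_0$ is transverse to $D_1,\dots,D_s$, and that $g_0$ is algebraic over $K(g_1,\dots,g_s)$. Then $g_0$ is $\partial_1$-algebraic and $\partial_2$-algebraic over $K$.
\end{lemma}

\begin{proof}
Let $\cD=L[\partial_1,\partial_2]$ be the ring of differential operators. Following Johnson \cite{Joh}, we view the space of K\"ahler differentials $\Omega_{L/K}$ as a $\cD$-module, with $\partial_i(dg)=d(\partial_ig)$.

A finitely generated $\cD$-module $M$ has a characteristic variety $\Ch(M)\subset\operatorname{Spec}L[\xi_1,\xi_2]$. We use two standard facts \cite[Appendix~D]{HTT}:
\begin{itemize}
\item $\Ch(M)=\Ch(M')\cup\Ch(M/M')$ for every submodule $M'$;
\item $M$ has finite dimension over $L$ if $\Ch(M)\subset\{0\}$.
\end{itemize}

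Set $M_i=\cD\cdot dg_i$ and $D_i=a_i\partial_1+b_i\partial_2$. For some $n$, the element $D_i^ng_i$ is algebraic over $K(g_i,\dots,D_i^{n-1}g_i)$. So $dg_i$ is annihilated by an operator with principal symbol $(a_i\xi_1+b_i\xi_2)^n$. Thus $\Ch(M_i)$ is contained in the line $\Lambda_i$ defined by $a_i\xi_1+b_i\xi_2=0$.

Since $g_0$ is algebraic over $K(g_1,\dots,g_s)$, we have $M_0\subset M_1+\dots+M_s$. Therefore
$$\Ch(M_0)\subset\Lambda_0\cap(\Lambda_1\cup\dots\cup\Lambda_s)\subset\{0\}.$$
So the differentials $d(\partial_1^i\partial_2^jg_0)$ span a space of finite dimension. This means that the elements $\partial_1^i\partial_2^jg_0$ generate an extension of $K$ of finite transcendence degree.
\end{proof}

\subsection{The case of $q$-difference systems}\label{sec:param}

\begin{proof}[Proof of Theorem~\ref{thm:param}]
Let $f\in k(x)(F_1,\dots,F_m)$ be $D$-algebraic, where $D=\partial_t+a\delta$. Set $c=\partial_tq/q\in k^*$. A computation on monomials gives $\partial_t\s^l=\s^l(\partial_t+lc\,\delta)$. Hence
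$$D_l\,\s^l=\s^lD,\qquad\text{where } D_l=\partial_t+\bigl(\s^l(a)-lc\bigr)\delta .$$
So $\s^lf$ is $D_l$-algebraic over $k(x)$.

The directions $D_l$ are pairwise transverse. Indeed, the Laurent expansion of $\s^l(a)-\s^{l'}(a)$ at $0$ has no constant term, so it cannot equal $(l-l')c$ when $l\neq l'$.

By \eqref{eq:explicit}, whose proof uses only the system, some $\s^sf$ belongs to $k(x)(f,\dots,\s^{s-1}f)$. Lemma~\ref{lem:transverse}, applied to $k(x)\subset k((x))$ with the derivations $\delta$ and $\partial_t$, shows that $\s^sf$ is differentially algebraic. So is $f$.

Finally, $q$ is transcendental over $\Q$ because $\partial_tq\neq0$. By Theorem~\ref{thm:trans}, $f$ is rational.
\end{proof}

\begin{rmk}
For the equations attached to genus zero walks, \cite{DH} also excludes the equations that mix the two derivations. This cannot hold in our generality. The series $f=\sum_{n\geq0}q^{n(n-1)/2}x^n$ satisfies both $f=1+x\,\s f$ and $2q\,\partial_qf=\delta^2f-\delta f$.
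\end{rmk}

\subsection{Walks in the quarter plane}\label{sec:walks}

Let $S(x,y)=\sum d_{i,j}x^iy^j$ be the Laurent polynomial of the weighted steps, and let $(i_0,j_0)$ be the starting point. Let $m_1,m_2\geq0$ be the smallest integers such that $x^{m_1}y^{m_2}S$ is a polynomial. Removing the last step of a walk gives the functional equation \cite[\S2]{BBMM}
\begin{equation}\label{eq:kernel}
x^{m_1}y^{m_2}(1-tS)\,Q=x^{m_1+i_0}y^{m_2+j_0}-\sum_{j<m_2}A_j(x,t)\,y^j-\sum_{i<m_1}B_i(y,t)\,x^i .
\end{equation}
The series $A_j\in\C[x][[t]]$ and $B_i\in\C[y][[t]]$ are finite linear combinations, with polynomial coefficients, of the series $[y^l]Q$, $[x^l]Q$ and $[x^ly^{l'}]Q$.

\begin{proof}[Proof of Theorem~\ref{thm:walks}]
Write $\partial_x,\partial_t$ for the partial derivatives. Take a differential equation in $t$ for $Q$ with polynomial coefficients, divide it by the largest possible power of $y$, and set $y=0$. This shows that $Q(x,0,t)$ is $\partial_t$-algebraic. Repeating the argument with $(Q-Q(x,0,t))/y$, and doing the same with $x$, we see that all the $A_j$ and $B_i$ are $\partial_t$-algebraic.

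Let $L$ be the field of Puiseux series in $t$ over $\overline{\C(x)}$, and let $K$ be the algebraic closure of $\C(x,t)$ in $L$. At $t=0$, the polynomial $x^{m_1}y^{m_2}(1-tS)$ reduces to $x^{m_1}y^{m_2}$. So it has $m_2$ roots $y_1,\dots,y_{m_2}\in K^*$ of positive valuation. Differentiating $S(x,y_l)=1/t$ gives
$$(\partial_yS)(x,y_l)\,\partial_ty_l=-t^{-2}.$$
Hence these roots are simple and $\partial_ty_l\neq0$.

Substitute $y=y_l$ in \eqref{eq:kernel}, for $l=1,\dots,m_2$. The left-hand side vanishes, and we obtain a Vandermonde system for the $A_j$. So each $A_j$ belongs to the field generated over $K$ by the elements $B_i(y_l,t)$.

We claim that $B_i(y_l,t)$ is algebraic for a direction transverse to $\partial_t$. If $\partial_xy_l=0$, it is annihilated by $\partial_x$. Otherwise, $y_l$ and $t$ are algebraically independent over $\C$, and we set
$$D_l=\partial_t-\frac{\partial_ty_l}{\partial_xy_l}\,\partial_x .$$
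This direction is transverse to $\partial_t$, and it satisfies $D_ly_l=0$ and $D_lt=1$. Thus $D_l^n(B_i(y_l,t))=(\partial_t^nB_i)(y_l,t)$ for all $n$. It follows that $B_i(y_l,t)$ is $D_l$-algebraic over $K$, as claimed.

By Lemma~\ref{lem:transverse}, each $A_j$ is $\partial_x$-algebraic. The $B_i(y,t)$ do not depend on $x$, so \eqref{eq:kernel} shows that $Q$ is $\partial_x$-algebraic. The argument for $y$ is symmetric.
\end{proof}

\appendix

\section{Arithmetic estimates}\label{app:arith}

\subsection{Common zeros of the two denominators}

We use the setting of \S\ref{sec:integrality}: the field $k$ is a finite extension of $k_0(q)$, where $k_0=\Q(T_1,\dots,T_\ell)$ and $q$ is transcendental over $k_0$.

\begin{lemma}\label{lem:gcd}
Let $I,J\in k[X]$ be nonzero. There exist an integer $n_0$ and a finite set $\Sigma$ of places such that, for $n\geq n_0$, no place outside $\Sigma$ is a common zero of $I(n)$ and $J(q^n)$.
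\end{lemma}

\begin{proof}
Taking norms, we find nonzero $A,B\in k_0[X,Y]$ such that $I$ divides $A(X,q)$ and $J$ divides $B(X,q)$ in $k[X]$. After dividing by their contents, we may assume that the coefficients of $A$, seen as a polynomial in $X$, generate the unit ideal of $k_0[Y]$, and likewise for $B$.

Let $\Sigma$ consist of the poles of $q$ and of the coefficients of the two quotients. If $w\notin\Sigma$ is a common zero of $I(n)$ and $J(q^n)$, then the residue $y\in\overline{k_0}$ of $q$ at $w$ satisfies
\begin{equation}\label{eq:AB}
A(n,y)=0,\qquad B(y^n,y)=0 .
\end{equation}
It remains to show that \eqref{eq:AB} has no solution when $n$ is large. This is clear if $A$ does not depend on $Y$. So assume that it does, and let $a\in k_0[X]$ be its leading coefficient in $Y$.

Choose a point $\tau\in\Q^\ell$ with two properties. First, the coefficients of $A$, of $B$ and of the two B\'ezout identities belong to the local ring $\cO_\tau$ of $\Q[T_1,\dots,T_\ell]$ at $\tau$. Second, $a$ does not specialize to zero at $\tau$. Let $\bar A,\bar B\in\Q[X,Y]$ be the specializations of $A,B$. By the B\'ezout identities, $\bar A(X,z)$ and $\bar B(X,z)$ are nonzero polynomials for every $z\in\overline\Q$.

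For large $n$, the element $a(n)$ is a unit of $\cO_\tau$. A solution $y$ of \eqref{eq:AB} is then integral over $\cO_\tau$, and the specialization extends to $\cO_\tau[y]$. We obtain $z\in\overline\Q$ such that $\bar A(n,z)=\bar B(z^n,z)=0$.

Let $\mathrm h$ be the absolute logarithmic Weil height. The height of a root of a nonzero polynomial is at most the height of the polynomial plus $\log 2$; see \cite[\S1.6]{BG}. Hence, with $C$ independent of $n$ and $z$,
$$\log n\leq C(1+\mathrm h(z)),\qquad n\,\mathrm h(z)\leq C(1+\mathrm h(z)).$$
For $n\geq2C$, the second inequality gives $\mathrm h(z)\leq1$. The first one then bounds $n$.
\end{proof}

\subsection{Size of the coefficients}\label{sec:size}

In the rest of this appendix, $k$ is a finitely generated field with transcendence basis $T=(T_1,\dots,T_\ell)$ over $\Q$. Let $e=[k:\Q(T)]$ and let $\cO$ be the integral closure of $\Z[T]$ in $k$. Let $\T$ be the torus $|T_1|=\dots=|T_\ell|=1$ in $\C^\ell$, with its Haar probability measure. For $\alpha\in\cO$, we set
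$$\|\alpha\|=\sup_\iota|\iota(\alpha)|,$$
where $\iota$ runs over the embeddings of $k$ in $\C$ such that $\iota(T)\in\T$. This quantity is finite because $\alpha$ is integral over $\Z[T]$. It is subadditive and submultiplicative.

The norm $\Nm\alpha$ from $k$ to $\Q(T)$ belongs to $\Z[T]$. The points with algebraically independent coordinates have full measure in $\T$, so
\begin{equation}\label{eq:norm}
1\leq\sup_\T|\Nm\alpha|\leq\|\alpha\|^e\qquad\text{for }\alpha\in\cO\setminus\{0\}.
\end{equation}

For number fields, the next estimate is due to Popken and Mahler \cite{Mah}.

\begin{lemma}\label{lem:size}
Let $f\in k[[x]]$ be differentially algebraic. There exist $a\in\cO\setminus\{0\}$ and $I\in\cO[X]$ without positive integer roots such that
$$D_n=a\prod_{j=1}^nI(j)^{\lfloor n/j\rfloor}$$
has the following properties for $n\geq2$ and $0\leq i\leq n$:
$$D_nf_i\in\cO,\qquad\log\|D_n\|\leq Cn\log^2n,\qquad\log\|D_nf_i\|\leq Cn\log^2n .$$
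\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:rec} with $\theta=\delta$. Clear the denominators in \eqref{eq:rec} and rename $I(N+X)$ as $I(X)$. Then $I$ and $R$ have coefficients in $\cO$, and $I(n)g_n$ is a sum of terms \eqref{eq:terms}.

Choose $c$ so large that, for every $n\geq1$, the number $b_n=(n+1)^c$ bounds both $\|I(n)\|$ and the sum of the norms of the factors in front of the products $\prod g_{n_i}$ in these terms. Set
$$E_n=\prod_{j\leq n}I(j)^{\lfloor n/j\rfloor},\qquad B_n=\prod_{j\leq n}b_j^{\lfloor n/j\rfloor}.$$

If $\sum n_i\leq n-1$, then $\sum_i\lfloor n_i/j\rfloor\leq\lfloor(n-1)/j\rfloor$ for every $j$. So the quotient $E_n/(I(n)\prod_iE_{n_i})$ is a product of nonnegative powers of the $I(j)$. Its norm is at most $B_n/(b_n\prod_iB_{n_i})$. By induction on $n$, we obtain
$$E_ng_n\in\cO\quad\text{and}\quad\|E_ng_n\|\leq B_n .$$
It follows that $E_ng_i\in\cO$ and $\|E_ng_i\|\leq B_n$ for all $i\leq n$.

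Finally, $\log B_n\leq cn\sum_{j\leq n}\frac{\log(j+1)}{j}=O(n\log^2n)$. We conclude by taking for $a$ a common denominator of $f_0,\dots,f_N$.
\end{proof}

\subsection{A Liouville inequality}

Averaging over embeddings, as we do below, is the idea behind Moriwaki's heights on finitely generated fields \cite{Mor}.

\begin{lemma}\label{lem:liouville}
Let $q\in k^*$ be an algebraic number which is not a root of unity. Let $(\alpha_n)$ be an infinite sequence in $\cO\setminus\{0\}$ and let $s_n\geq\max(1,\log\|\alpha_n\|)$. There is an absolute value on $k$ such that
\begin{enumerate}
\item $|q|>1$, and $|\alpha|\leq\|\alpha\|$ for all $\alpha\in\cO$;
\item for each $I\in\cO[X]$ without positive integer roots, there is $C$ such that $|I(j)|\geq(j+1)^{-C}$ for all $j\geq1$;
\item $\log|\alpha_n|\geq-Cs_n$ for some $C$ and infinitely many $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $q$ is not an algebraic integer. Then $|q|>1$ for some $p$-adic absolute value on $\Q(q)$, which we normalize by $|p|=1/p$. Extend it to $\Q(q)(T)$ by the Gauss norm, and then to $k$. We have $|\alpha|\leq1$ on $\cO$, which gives (1) by \eqref{eq:norm}.

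Let $\alpha\in\cO\setminus\{0\}$ and let $\nu\in\Z$ be a nonzero coefficient of $\Nm\alpha$. Its usual absolute value is at most $\sup_\T|\Nm\alpha|\leq\|\alpha\|^e$. Since $\Nm\alpha/\alpha\in\cO$, we get
$$|\alpha|\geq|\Nm\alpha|\geq|\nu|\geq\|\alpha\|^{-e}.$$
This proves (2) and (3).

Suppose now that $q$ is an algebraic integer. By Kronecker's theorem, it has a complex conjugate $q'$ with $|q'|>1$. Let $b\in\T$ have algebraically independent coordinates. There is an embedding $\iota_b:k\to\C$ which sends $T$ to $b$ and $q$ to $q'$. The associated absolute value satisfies (1). It satisfies (2) because a nonzero complex polynomial is bounded below on the positive integers when it has no root there.

We choose $b$ so that (3) holds. By \eqref{eq:norm}, the functions
$$\psi_n=e-\frac{\log|\Nm\alpha_n|}{s_n}$$
are nonnegative on $\T$. A nonzero polynomial with integer coefficients has Mahler measure at least one \cite[\S1.6]{BG}, so $\int_\T\psi_n\leq e$. By Fatou's lemma, $\liminf\psi_n(b)$ is finite for almost every $b$. For such a point, the inequality
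$$|\iota_b(\alpha_n)|\geq|(\Nm\alpha_n)(b)|\,\|\alpha_n\|^{1-e}$$
gives (3).
\end{proof}

\section{Analytic estimates}\label{app:analytic}

In this appendix, $k$ carries an absolute value, archimedean or not, such that $|q|>1$. We fix a solution $F\in k[[x]]^m$ of \eqref{eq:system} and keep the notation of \S\ref{sec:degrees}.

\subsection{Convergence of the solutions}

We call a series $w=\sum w_jx^j$ \emph{moderate} if $\log^+|w_j|=o(j^2)$. A polynomial in $x$ and in moderate series is moderate. We use the truncated norms
$$|w|_{n,r}=\sum_{j\leq n}|w_j|r^j,$$
which are submultiplicative on $k[x]/(x^{n+1})$. For a vector, we add the norms of the components.

\begin{lemma}\label{lem:regimes}
Let $w$ be moderate, let $\lambda>1$ and let $b\geq0$. There is a constant $C$ such that, for all $n$ and all $0<r<1$,
$$|w|_{n,\lambda r}\leq r^{-b}\quad\Longrightarrow\quad|w-w(0)|_{n,r}\leq C\sqrt r .$$
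\end{lemma}

\begin{proof}
Set $j_0=(b+1)\log(1/r)/\log\lambda$. The terms with $j_0<j\leq n$ contribute at most $\lambda^{-j_0}r^{-b}=r$. For $1\leq j\leq j_0$, we have $r\leq\lambda^{-j/(b+1)}$, and so
$$|w_j|r^j\leq\sqrt r\,|w_j|\,\lambda^{-j^2/(2b+2)}.$$
Since $w$ is moderate, the sum of these bounds over all $j\geq1$ is $O(\sqrt r)$.
\end{proof}

For linear equations, the next statement follows from the work of B\'ezivin \cite{Bez}.

\begin{lemma}\label{lem:conv}
If the components of $F$ are moderate, then they converge.
\end{lemma}

\begin{proof}
Write $u_1=x^au$ with $u(0)\neq0$, and set $z=u\cdot F(qx)$. By \eqref{eq:homog}, the series $x^au$ and the components of $x^az$ are polynomials in $x$ and $F$. In particular, $u$ and $z$ are moderate.

Suppose that $F$ does not converge. For large $n$, define $r_n>0$ by $|F-F(0)|_{n,r_n}=1$. The sequence $(r_n)$ is nonincreasing and tends to $0$.

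It cannot decrease exponentially. Indeed, for each $\varepsilon>0$, there is $C\geq1$ such that the $j$-th coefficient of $F$ has norm at most $Ce^{\varepsilon j^2}$. This gives $r_n\geq e^{-\varepsilon n}/(2C)$. Hence, with $\lambda=|q|^{1/2}$, there are infinitely many $n$ such that $r_{n+a}\geq r_n/\lambda$.

Let $n$ tend to infinity along these indices, and set $r=r_n/\lambda^2$. Then $|F|_{n+a,\lambda r}$ is bounded, and so are $|x^au|_{n+a,\lambda r}$ and $|x^az|_{n+a,\lambda r}$. Therefore $|u|_{n,\lambda r}$ and $|z|_{n,\lambda r}$ are at most $r^{-a-1}$ for large $n$. By Lemma~\ref{lem:regimes},
$$|u-u(0)|_{n,r}\to0\quad\text{and}\quad|z-z(0)|_{n,r}\to0 .$$
Since $u(0)\neq0$, it follows that $|z/u-z(0)/u(0)|_{n,r}\to0$. But $z/u=F(qx)$ and $|q|r=r_n$, so this norm equals $|F-F(0)|_{n,r_n}=1$. This is a contradiction.
\end{proof}

\subsection{Growth of the meromorphic continuation}

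For a polynomial $P$ in $x,X_0,\dots,X_m$, or a vector of such polynomials, let $\mathsf L(P)$ be the sum of the absolute values of its coefficients. We use the inequality
\begin{equation}\label{eq:gelfond}
\mathsf L(G)\,\mathsf L(P)\leq C^{\deg(GP)}\,\mathsf L(GP),
\end{equation}
where $\deg$ is the total degree and $C$ depends only on $m$. It follows from Gelfond's lemma in the archimedean case and from Gauss's lemma otherwise \cite[\S1.6]{BG}.

\begin{lemma}\label{lem:growth}
Assume that $F$ converges and that \eqref{eq:system} has polynomial degree growth. There are $\rho>0$ and $C$ with the following property. For every power of two $l\geq2$, there exists $h\in k[[x]]$ with $h(0)=1$ such that, for $r=\rho|q|^l$ and all $i$,
$$\log|h|_r\leq e^{C\log^2l},\qquad\log|hF_i|_r\leq e^{C\log^2l}.$$
\end{lemma}

\begin{proof}
By Remark~\ref{rmk:normal}, we may replace $F(x)$ by $F(q^{-j}x)$ for a large $j$. So we assume that $c:=\max_i|\gamma_i|_1$ is finite, and we prove the statement with $\rho=1$. Note that $c\geq1$.

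Multiply $P^{[l]}$ by a constant so that, in \eqref{eq:homog},
$$u_l=x^{\mu_l}\widetilde u_l\qquad\text{with }\widetilde u_l(0)=1 .$$
Let $a_l$ be the total degree of $P^{[l]}$, and set $s_l=1+a_l+\log^+\mathsf L(P^{[l]})$. We compare $s_{2l}$ with $s_l$.

Since $\Phi^{[2l]}(x,Y)=\Phi^{[l]}(q^lx,\Phi^{[l]}(x,Y))$, there is a polynomial $G$ such that
\begin{equation}\label{eq:double}
P^{[l]}\bigl(q^lx,P^{[l]}(x,X)\bigr)=G(x,X)\,P^{[2l]}(x,X).
\end{equation}
The left-hand side has total degree at most $(d_l+1)a_l$, and its norm $\mathsf L$ is at most $|q|^{la_l}\,\mathsf L(P^{[l]})^{d_l+1}$. In particular, $a_{2l}$ and $\deg G$ are at most $(d_l+1)a_l$.

To bound $P^{[2l]}$, we need a lower bound for $G$. Evaluating \eqref{eq:double} at $X=\gamma(x)$ gives
$$u_l(x)^{d_l}\,u_l(q^lx)=G(x,\gamma(x))\,u_{2l}(x).$$
So the first nonzero coefficient of $G(x,\gamma(x))$ is $q^{l\mu_l}$. Hence
$$1\leq|G(x,\gamma(x))|_1\leq\mathsf L(G)\,c^{\deg G}.$$
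Combining this with \eqref{eq:gelfond}, we obtain
$$\log\mathsf L(P^{[2l]})\leq(d_l+1)\log\mathsf L(P^{[l]})+la_l\log|q|+C(d_l+1)a_l .$$
Therefore $s_{2l}\leq C(l+d_l)s_l$. As $d_l$ grows polynomially, we find $\log s_l=O(\log^2l)$ when $l$ runs through the powers of two.

Finally, set $h(x)=\widetilde u_l(q^{-l}x)$. By \eqref{eq:homog}, the vector $h\gamma$ is obtained from $x^{-\mu_l}P^{[l]}(x,\gamma(x))$ by substituting $q^{-l}x$ for $x$. For $r=|q|^l$, this gives
$$|h\gamma_i|_r\leq\mathsf L(P^{[l]})\,c^{d_l}\leq e^{Cs_l}$$
for $0\leq i\leq m$. Since $\gamma=(1,F_1,\dots,F_m)$, the lemma follows.
\end{proof}

\end{document}
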